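\documentclass[12pt]{article}
\title{The $O(n)$ loop model on triangulations of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{open}{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbf p}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
We compute the free energy of the $O(n)$ loop model on random triangulations whose genus is proportional to their size, for every $n>0$ and every fugacity, and we determine when macroscopic loops appear. When they do, their lengths follow the Poisson--Dirichlet law of parameter $n/2$. The proofs use Tutte's decomposition and an edge flip.
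\end{abstract}

\section{Introduction}

Budzinski and Louf \cite{BL1} counted, up to subexponential factors, the triangulations whose genus grows linearly with their size. The aim of this paper is to add matter to these surfaces. We solve the $O(n)$ loop model on them, and find a phase transition at which loops of macroscopic length appear.
\medskip

The $O(n)$ model is one of the basic models of two-dimensional gravity coupled to matter. On the sphere it was solved in \cite{GK,EK}, and a combinatorial theory was built in \cite{BBG1,BBG2,Budd}. Surfaces of fixed genus are treated in \cite{BE,BGF}. For large genus, physicists predict a growth of the form $(2g)!\,A^{-2g}$, where $A$ is the height of the barrier in an effective potential \cite{David,MSW}. For the $O(n)$ model this is discussed, in the double scaling limit, in \cite{EZJ}.

Rigorous results in genus proportional to the size are known for unicellular maps \cite{ACCR,EFLW}, triangulations \cite{BL1} and bipartite maps \cite{BL2}. They rest on a bijection or on exact recurrences, which are not available for a general loop weight. Lions \cite{Lions} recently proved local planarity of uniform triangulations without such recurrences, and pointed out that his argument should extend to decorated ones. It is based on estimates that are precise up to exponential factors, which do not determine a free energy. To our knowledge, neither the free energy nor the existence of a phase transition had been established in the literature on this regime. (For the Ising model with no constraint on the genus, see \cite{BRW}.)

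A {\bf triangulation} is a connected orientable surface obtained by gluing the sides of finitely many triangles in pairs. It is rooted at a side of a triangle. A {\bf configuration} is a triangulation together with a set of vertex-disjoint cycles of its dual cubic multigraph, called {\bf loops}. The length of a loop is the number of triangles that it visits. We fix $n>0$ and $\kappa>0$, and give a configuration the weight
\[
n^{\#\text{loops}}\;\kappa^{\#\text{visited triangles}} .
\]
Let $Z_{N,g}$ be the total weight of the configurations of genus $g$ with $2N$ triangles, and let $\P_{N,g}$ be the corresponding probability measure.

Our results are expressed through planar quantities. Give each triangle an extra weight $t$, and let $W_p=W_p(t)$ be the total weight of the planar configurations with a boundary of length $p$ that no loop crosses (see Section~\ref{sec:planar}). Let $t_c$ be the radius of convergence of $W_1$. For $t<t_c$ put
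\[
c=\frac1{\kappa t},\qquad x_*=\frac c2,\qquad r=\lim_{p\to\infty}W_p^{1/p},\qquad W(x)=\sum_{p\ge0}\frac{W_p}{x^{p+1}} .
\]
We will see that $r<x_*$. For $r\le x<c-r$ define
\begin{equation}\label{eq:y}
y(x)=x-tx^2-2W(x)-nW(c-x),\qquad V(x)=\int_r^x y(u)\,du .
\end{equation}
The {\bf effective potential} $V$ has a unique maximizer $x_t$ on $[r,x_*]$. We set
\[
A(t)=V(x_t),\qquad \Theta(t)=-\frac{A(t)}{tA'(t)} .
\]

\begin{thm}[Free energy]\label{thm:enum}
The function $\Theta$ is a decreasing homeomorphism from $(0,t_c)$ onto $(0,1/2)$. If $g_N/N\to\theta\in(0,1/2)$ and $\Theta(t_\theta)=\theta$, then
\[
Z_{N,g_N}=(2g_N)!\;A(t_\theta)^{-2g_N}\;t_\theta^{-2N}\,e^{o(N)} .
\]
\end{thm}

We write $f(\theta)=-\log t_\theta-\theta\log A(t_\theta)$ for the free energy. The order parameter is
\[
\rho(\theta)=\theta\,\frac{x_t\,y(x_t)}{A(t)}\quad\text{at }t=t_\theta .
\]
It is positive if $y(x_*)>0$ and zero otherwise. Recall that the Poisson--Dirichlet law $\mathrm{PD}(\alpha)$ is the law of the ranked pieces in a stick-breaking with i.i.d.\ $\mathrm{Beta}(1,\alpha)$ proportions.

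\begin{thm}[Loops]\label{thm:loops}
Let $g_N/N\to\theta\in(0,1/2)$. The following hold under $\P_{N,g_N}$.
\begin{enumerate}
\item[(i)] The fraction of triangles that lie on non-contractible loops converges in probability to $\rho(\theta)$. The contractible loops are microscopic:
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\P_{N,g_N}(\text{the root triangle is on a contractible loop longer than }R)=0 .
\]
\item[(ii)] Let $\ell_1\ge\ell_2\ge\cdots$ be the lengths of the loops. If $\rho(\theta)>0$, then in the sense of finite-dimensional distributions
\[
\frac{(\ell_1,\ell_2,\dots)}{2N\rho(\theta)}\xrightarrow[N\to\infty]{(d)}\mathrm{PD}(n/2).
\]
\end{enumerate}
\end{thm}

\begin{thm}[Phase diagram]\label{thm:phase}
There is $\theta_c=\theta_c(n,\kappa)\in[0,1/2]$ such that $\rho(\theta)>0$ if and only if $\theta>\theta_c$. We have $\theta_c=1/2$ if and only if $\kappa\le1/2$, and $\theta_c=0$ if and only if
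\begin{equation}\label{eq:dense}
n\le2\qquad\text{and}\qquad\kappa\ge\kappa_*(n):=\Big(1+\sqrt{\tfrac{2-n}{6+n}}\Big)^{-1}.
\end{equation}
In all other cases the transition is of second order: $f$ is $C^1$ but not $C^2$ at $\theta_c$, and $\rho(\theta)\sim C(\theta-\theta_c)$ as $\theta\downarrow\theta_c$, for some $C>0$.
\end{thm}

Note that $1/2$ is the inverse of the connective constant of the cubic tree, while $\kappa_*(n)$ is the dilute critical point of the planar model \cite{GK,BBG2}. The law $\mathrm{PD}(n/2)$ is the one predicted for unoriented loop models in dimension three and higher \cite{NCSOS,GUW}. Schramm \cite{Schramm} proved a Poisson--Dirichlet limit for random transpositions, and macroscopic loops in a different loop model on sparse random graphs are obtained in \cite{Klippel}.

Section~\ref{sec:planar} collects the planar facts that we need. In Section~\ref{sec:enum} we cut the surface along its non-contractible loops and count the rest by peeling, which gives Theorems~\ref{thm:enum} and~\ref{thm:phase}. In Section~\ref{sec:loops} we show that the long loops touch each other at uniformly spread places. Flipping an edge at such a place splits or merges loops, and this identifies the law of their lengths. Constants $C$ may change from line to line and never depend on $N$.

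\section{Discs and the effective potential}\label{sec:planar}

An empty triangle has three {\bf free} sides. A visited triangle has two crossed sides and one free side. To build a {\bf patch} with perimeters $\p=(p_1,\dots,p_L)$, take finitely many triangles and $L$ labelled polygons, called {\bf holes}. The $i$th hole has $p_i$ sides, all free, one of which is marked. Glue all the sides in pairs, orientably, free to free and crossed to crossed, so that every component contains a hole. Topological notions refer to the surface with a small disc removed from the middle of each hole. The weight $\wt$ of a patch has a factor $t$ per empty triangle, $h:=\kappa t=1/c$ per visited triangle and $n$ per loop.

A {\bf disc} is a connected patch of genus $0$ with one hole, and an {\bf annulus} is one with two holes. Then $W_p$ is the total weight of the discs of perimeter $p$, with $W_0=1$.

The triangles of a loop, glued along their crossed sides, form a {\bf ring}. A {\bf cell} of degree $k\ge1$ is either an empty triangle (if $k=3$), or a ring with $k$ outer free sides whose inside is filled with a disc. One outer side is marked. The cells of degree $k$ have total weight
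\begin{equation}\label{eq:q}
q_k=t\mathbf 1_{k=3}+n\sum_{l\ge0}\binom{k+l-1}{l}h^{k+l}W_l .
\end{equation}
The marked side of the hole of a disc is glued either to a cell or to another side of the hole. This gives Tutte's equation, in the form used in \cite{BBG1,Budd}:
\begin{equation}\label{eq:tutte}
W_p=\sum_{k\ge1}q_kW_{p+k-2}+\sum_{i+j=p-2}W_iW_j\qquad(p\ge1).
\end{equation}
By \eqref{eq:q} we have $Q(x):=\sum_kq_kx^{k-1}=tx^2+nW(c-x)$. Therefore
\begin{equation}\label{eq:beta}
\beta(x):=\frac{y(x)}x=1-\sum_{k\ge1}q_kx^{k-2}-2\sum_{j\ge0}W_jx^{-j-2}.
\end{equation}
In particular $y(x)$ is strictly decreasing in $t$.

We will also use the variable $z$ defined by $x=x_*(1+z)$. Put
\[
\gamma=\frac1{2\kappa},\qquad a=1-\gamma,\qquad b=1-2\gamma,\qquad \eps=1-\frac r{x_*},\qquad w_p=\frac{W_p}{x_*^{p+2}} .
\]
Each $w_p$ is a power series in $t$ with non-negative coefficients and no constant term. With $u(z)=a+bz-\gamma z^2$, we have
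\[
w(z):=\frac{W(x)}{x_*}=\sum_{p\ge0}\frac{w_p}{(1+z)^{p+1}},\qquad Y(z):=\frac{y(x)}{x_*}=u(z)-2w(z)-nw(-z).
\]

\begin{lemma}\label{lem:disc}
We have $0<t_c<\infty$, and the following hold for $0<t<t_c$.
\begin{enumerate}
\item[(i)] $W_p\le r^p$ and $2\le r<x_*$.
\item[(ii)] The function $y$ is strictly concave. The function $r(t)$ is analytic, and for $x$ near $r$ the ratio $y(x)/\sqrt{x-r}$ is positive and analytic in $(x,t)$.
\item[(iii)] If $|1+z|$ and $|1-z|$ exceed $1-\eps$, then
\begin{equation}\label{eq:loop}
w(z)^2+w(-z)^2+nw(z)w(-z)-u(z)w(z)-u(-z)w(-z)=2\gamma w_1-2aw_0 .
\end{equation}
\end{enumerate}
\end{lemma}

Equation \eqref{eq:loop} is the classical loop equation of the model \cite{EK}. We include its short proof.

\begin{proof}
(i) There are exponentially many planar configurations, so $t_c>0$. Joining two discs at their roots gives $W_{i+j}\ge W_iW_j$, and $W_1>0$. Hence $r$ exists and equals $\sup_pW_p^{1/p}$. Plane trees give $r\ge2$. By \eqref{eq:tutte},
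\[
W_1\ge n\sum_{i,l\ge0}\binom{i+l}lh^{i+l+1}W_iW_l .
\]
So if $W_1$ is finite, then all $W_p$ are finite and $2hr\le1$. Thus $t_c<\infty$, and applying this at a slightly larger $t$ gives $r<x_*$. As a supremum of convex functions of $\log t$, the function $\log r$ is convex, hence continuous.

(ii) Concavity follows from \eqref{eq:y}, since $W$ is convex. Write $\langle\cdot\rangle$ for the linear form that sends $v^i\bar v^j$ to $W_iW_j$. For $r<|x|<c-r$, summing \eqref{eq:tutte} gives
\begin{equation}\label{eq:quad}
W^2-(x-Q)W+\Pi=0,\qquad \Pi(x)=1-\Big\langle\frac{Q(x)-Q(v)}{x-v}\Big\rangle .
\end{equation}
Hence $y^2=(x-Q)^2-4\Pi$ extends analytically to $|x|<c-r$, jointly in $(x,t)$. By Pringsheim's theorem $W$ is singular at $r$. So is $y$, which forces $y(r)=0$.

For $t<t'<t_c$ we get $y_t(r(t'))>y_{t'}(r(t'))=0$. By concavity, $y$ grows at least linearly to the right of $r$, so the zero of $y^2$ at $r$ has order at most two. Order two would make $y$ analytic. The zero is therefore simple, and the implicit function theorem concludes.

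(iii) We have $\Pi(x)=1-t(x+W_1)-nI(x)$, where $I(x)=\langle(c-x-\bar v)^{-1}(c-v-\bar v)^{-1}\rangle$. The identity
\[
\frac1{c-v-\bar v}\Big(\frac1{x-v}+\frac1{c-x-\bar v}\Big)=\frac1{(x-v)(c-x-\bar v)}
\]
gives $I(x)+I(c-x)=W(x)W(c-x)$. Add \eqref{eq:quad} at $x$ and at $c-x$, divide by $x_*^2$, and continue analytically.
\end{proof}

By (ii), $y$ is positive on $(r,x_t)$, and $x_t$ is the zero of $y$ in $(r,x_*]$ if there is one, and $x_*$ otherwise.

Let $\Ann(i,j)$ be the total weight of the annuli with perimeters $(i,j)$. Let $\Ann^\circ(i,j)$ be the weight of those whose loops are all contractible.

\begin{lemma}\label{lem:ann}
Let $t<t_c$. Then $\Ann^\circ(i,j)\le Cs^{i+j}$ for every $s>r$, and
\[
\Ann(i,j)\le e^{o(i+j)}\big(r(c-r)\big)^{(i+j)/2}.
\]
\end{lemma}

\begin{proof}
Decomposing at the marked side of the first hole gives
\[
\Ann^\circ(i,j)\le\sum_kq_k\Ann^\circ(i+k-2,j)+2\sum_lW_l\Ann^\circ(i-l-2,j)+jW_{i+j-2}.
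\]
Take $s>r$ with $\beta(s)>0$. By \eqref{eq:beta} and induction on the maximal number of edges, $\Ann^\circ(i,j)\le js^{i+j-2}/\beta(s)$. Since $s$ can be taken arbitrarily close to $r$, the first claim follows.

Filling the second hole of an annulus with a cell gives, injectively, a disc with a marked side of a triangle. Hence $\Ann(i,j)q_j\le3tW_i'(t)\le C(t')r(t')^i$ for every $t'\in(t,t_c)$. Keeping the term $l=\lfloor jr/(c-r)\rfloor$ in \eqref{eq:q} gives $q_j\ge(c-r)^{-j}e^{-o(j)}$. So $\Ann(i,j)\le e^{o(i+j)}r^i(c-r)^j$. Take the geometric mean with the symmetric bound.
\end{proof}

\subsection{The range of $\Theta$}

Differentiating \eqref{eq:loop} in $t$ at fixed $z$, and writing a dot for this derivative, we get
\begin{equation}\label{eq:dloop}
Y(z)\dot w(z)+Y(-z)\dot w(-z)=2a\dot w_0-2\gamma\dot w_1 .
\end{equation}
Note also that $A/x_*^2=\int_{-\eps}^0\max(Y,0)\,dz$ is decreasing in $t$.

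\begin{lemma}\label{lem:crit}
As $t\uparrow t_c$, either $A(t)\to0$ or $W_1'(t)\to\infty$.
\end{lemma}

\begin{proof}
Suppose that neither holds. By monotone convergence all $W_p(t_c)$ are finite, and at $t=t_c$ there are $r<s<\sigma<x_*$ with $y(s)>0$ and $y(\sigma)>0$.

We first bound $W_p'$. Since $W_1'\ge q_{p+1}W_p'$ by \eqref{eq:tutte}, each $\dot w_p$ stays bounded as $t\uparrow t_c$. Let $z=s/x_*(t_c)-1<0$. As $((1+z)/(1-z))^p\to0$, we have $\dot w(-z)\le C_\eta+\eta\dot w(z)$ for every $\eta>0$. Since $Y(z)$ stays away from $0$, \eqref{eq:dloop} shows that $\dot w(z)$ is bounded. Thus $W_p'(t_c)\le Cs^p$.

We now go beyond $t_c$. Substitute \eqref{eq:q} into \eqref{eq:tutte} and write the result as $W=T_t(W)$, where $T_t$ is a quadratic map with non-negative coefficients on sequences indexed by $p\ge1$. Let $\mathcal D$ be its differential at $t=t_c$ and $W=W(t_c)$. Put $v_p=\sigma^p(p+p_0)^{-2}$. For $p_0$ large, \eqref{eq:beta} and dominated convergence give
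\[
(\mathcal Dv)_p\le\big(1-\tfrac12\beta(\sigma)\big)v_p+Cr^p .
\]
The last term comes from the variation of the $q_k$, and is finite because $r+\sigma<c$. On the other hand $(W'-\mathcal DW')_p=(\partial_tT_t(W))_p\ge W_{p+1}>0$. Hence for $C_1$ large, $\bar v=v+C_1W'$ satisfies $\bar v\le Cv$ and $\bar v-\mathcal D\bar v\ge\frac14\beta(\sigma)v$.

Since $2\sigma<c$ and $\sum_{i+j=p-2}v_iv_j\le Cv_p$, we obtain for small $\delta>0$
\[
T_{t_c+\delta^2}(W+\delta\bar v)\le W+\delta\mathcal D\bar v+C\delta^2v\le W+\delta\bar v .
\]
But $W(t)$ is the increasing limit of the iterates of $T_t$ started from $0$. So $W_1(t_c+\delta^2)$ is finite, a contradiction.
\end{proof}

Put $D(x)=-t\,\partial_tV(x)$. By Lemma~\ref{lem:disc}(ii), $D(x)=-\int_r^xt\,\partial_ty$, and $D(x)\to0$ as $x\downarrow r$.

\begin{lemma}\label{lem:theta}
The function $A$ is $C^1$, with $-tA'=x_ty(x_t)+D(x_t)$. Moreover $0<\Theta<1/2$, $\limsup_{t\to0}\Theta=1/2$ and $\liminf_{t\to t_c}\Theta=0$.
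\end{lemma}

\begin{proof}
The ratio $A/x_*^2$ is the maximum over $z\le0$ of $\int_{-\eps}^zY$, an analytic function of $(z,t)$ with a unique maximizer $z_t$. So it is $C^1$, with derivative $\int_{-\eps}^{z_t}\dot Y<0$. This gives the formula for $A'$, and also $-tA'>2A$.

If $\Theta$ stayed away from $1/2$ near $0$, then $A$ would grow faster than $t^{-2}$, whereas $A\le x_*^2/2$. If $A\to0$ at $t_c$, then $A'/A$ is unbounded. Otherwise $x_t-r\ge A/x_*$ stays away from $0$, and $D(x_t)\ge2tW_1'\int_r^{x_t}x^{-2}dx\to\infty$ by Lemma~\ref{lem:crit}.
\end{proof}

\subsection{The sign of $y(x_*)$}

The number $y_0:=Y(0)=a-(2+n)\sum_pw_p$ has the sign of $y(x_*)$. It has a negative derivative in $t$, and tends to $a$ as $t\to0$.

\begin{prop}\label{prop:sign}
We have $y_0>0$ for all $t<t_c$ if and only if \eqref{eq:dense} holds.
\end{prop}

\begin{proof}
Write $w(z)=\mu_1-zJ(z)+z^2G(z)$ with $J$ and $G$ even. The numbers $\mu_1$, $\mu_2=J(0)$ and $\mu_3=G(0)$ are positive and increasing in $t$. We have
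\[
Y(z)=y_0+z\big(b+(2-n)J\big)-z^2\big(\gamma+(2+n)G\big),\qquad y_1:=Y'(0)=b+(2-n)\mu_2 .
\]
Subtract from \eqref{eq:loop} its value at $z=0$ and divide by $z^2$. This gives
\begin{equation}\label{eq:II}
2y_0G=(2+n)z^2G^2+2\gamma z^2G+\Phi(J),\qquad\Phi(J):=(2-n)J^2+2bJ+2\gamma\mu_1 .
\end{equation}
In particular $\Phi(\mu_2)=2y_0\mu_3$. Multiplying this by $2-n$, and using $(2+n)\mu_1=a-y_0$ and $4\gamma a=1-b^2$, we get
\begin{equation}\label{eq:B}
y_1^2=B+2(2-n)y_0\Big(\mu_3+\frac\gamma{2+n}\Big),\qquad B:=\frac{(6+n)b^2-(2-n)}{2(2+n)} .
\end{equation}
For $n\le2$, the condition $\kappa<\kappa_*$ is equivalent to $b<0<B$.

Assume \eqref{eq:dense}, so that $a>0$, and suppose that $y_0=0$ for some $t<t_c$. Strict concavity gives $y_1<0$. Then $b\le y_1<0$ and $B=y_1^2>0$, a contradiction.

Conversely, suppose that $y_0>0$ for all $t<t_c$ and that \eqref{eq:dense} fails. We let $t\uparrow t_c$. By \eqref{eq:dloop} at $z=0$ we have $\gamma\dot w_1\le a\dot w_0$, so $A\to0$ by Lemma~\ref{lem:crit}. Hence $\eps\to0$, since otherwise the limit of $Y$ would be strictly concave and non-negative on an interval to the left of $0$.

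Next, $\mu_1\le a/(2+n)$, and $\mu_2$ is bounded as well. For $n>2$ this follows from $\Phi(\mu_2)>0$. For $n\le2$, \eqref{eq:B} gives $y_1^2\ge B>0$, and $y_1\to b<0$ as $t\to0$. So
\begin{equation}\label{eq:neg}
y_1\le-\sqrt B\quad\text{for all }t<t_c\qquad(n\le2),
\end{equation}
and $0<\Phi(\mu_2)=\mu_2(y_1+b)+2\gamma\mu_1$ bounds $\mu_2$. Thus $\sum_p(p+1)w_p(t_c)<\infty$.

Let $\omega=\eps G(\eps)\ge0$. By dominated convergence, $J(\eps)-\omega=(\mu_1-w(\eps))/\eps=\mu_2+o(1)$. The equation $Y(-\eps)=0$, and then \eqref{eq:II} at $z=\eps$, become
\begin{equation}\label{eq:edge}
y_0/\eps=y_1+4\omega+o(1),\qquad 4\omega^2=\Phi(\mu_2)+o(1+\omega).
\end{equation}
So $\omega$ is bounded and $y_0\to0$.

Now pass to $t=t_c$ in \eqref{eq:II}, with $z=i\tau$ and $\tau>0$. Here $G=(\mu_1-\operatorname{Re}w(i\tau))/\tau^2>0$ and $J=-\operatorname{Im}w(i\tau)/\tau\le\mu_2$. We obtain
\begin{equation}\label{eq:imag}
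\Phi(J)=(2+n)\tau^2G^2+2\gamma\tau^2G>0 .
\end{equation}
As $\tau\to0$ we have $J\to\mu_2$ and $\tau G\to0$, so $\Phi(\mu_2)=0$ at $t_c$. By \eqref{eq:edge}, $\omega\to0$ and $y_1(t_c)\ge0$. For $n\le2$ this contradicts \eqref{eq:neg}. For $n>2$ the function $\Phi$ is concave and $\Phi'(\mu_2)=2y_1\ge0$, so $\Phi\le0$ to the left of $\mu_2$. This contradicts \eqref{eq:imag}.
\end{proof}

\section{Enumeration in high genus}\label{sec:enum}

In this section $t<t_c$ is fixed.

\subsection{Peeling}

A {\bf core} is a patch, possibly empty, whose loops are all contractible and whose components all have negative Euler characteristic. Pick a side of a hole of a core, say of the first hole. A {\bf step} at this side has one of the following outcomes.
\begin{itemize}
\item \emph{Cell.} The side is glued to a triangle, hence to a cell, of degree $k$ say. We remove the cell, and $p_1$ becomes $p_1+k-2$.
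\item \emph{Fold.} The side is glued to another side of the same hole, and erasing this edge detaches a disc, on the left or on the right, of perimeter $j\ge0$ say. We remove the disc, and $p_1$ becomes $p_1-j-2$.
\item \emph{Jump.} In the remaining case the side is glued to a side of a hole, called the target. Erasing this edge merges two holes or splits one, and lowers the total perimeter by $2$. We then remove the components that have become annuli. There are at most two.
\end{itemize}
What remains is a core with fewer edges. A jump raises its Euler characteristic by one, and the other steps preserve it. The original core is determined by the outcome (including the removed pieces) and the remaining core, and weights multiply.

Let $F(\p,m)$ be the total weight of the cores with perimeters $\p$, Euler characteristic $-m$ and at most $4N$ edges. We only consider lists $\p$ with $\sum p_i\le8N$. We compare $F$ with
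\[
H_\xi(\p)=\prod_i\varphi(p_i),\qquad\varphi(p)=\xi^p+Ks^p,\qquad K=N^{2/5},
\]
where $r<s<\xi$. The term $Ks^p$ accounts for small holes. Let $H^{1,i}_\xi(\p)$ be the same product with $\varphi(p_j)$ replaced by $\xi^{p_j}$ for $j\in\{1,i\}$.

\begin{lemma}\label{lem:jump}
Let $1<s_0<s<x_0\le x$. Suppose that the annuli of perimeters $(i,j)$ are given total weight at most $Cs_0^{i+j}$. For a target $\zeta$ on hole $i$, let $\mathcal J(\zeta)$ be the sum, over the outcomes of a jump to $\zeta$, of the weight of the removed annuli times the value of $H_\xi$ at the new perimeters. Then, uniformly in $\xi\in[x_0,x]$,
\[
\mathcal J(\zeta)\le\xi^{-2}H_\xi^{1,i}(\p)+\err(\zeta),\qquad\sum_\zeta\err(\zeta)\le CN^{4/5}H_\xi(\p).
\]
\end{lemma}

\begin{proof}
We list the contributions to $\sum_\zeta\err(\zeta)/H_\xi(\p)$.

A merge with no annulus creates the factor $\xi^{p_1+p_i-2}+Ks^{p_1+p_i-2}$. The first term is the main term. The second contributes at most $C/K$ per target, hence $CN/K$ in all.

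A split with no annulus into holes of perimeters $j+j'=p_1-2$ creates the factor
\[
\xi^{p_1-2}+K(\xi^js^{j'}+s^j\xi^{j'})+K^2s^{p_1-2}.
\]
The first term is the main term. Summed over $j$ and divided by $\varphi(p_1)\ge\xi^{p_1}$, the others contribute at most $CK+K^2p_1(s/\xi)^{p_1}\le CK^2$.

There remain the outcomes with annuli. An annulus joining the two new holes of a split contributes at most $C$. A single annulus joining a new hole of a split to an old hole contributes at most $CN/K$, because $\varphi(p_1-2-j)\le s^{-j-2}\varphi(p_1)$ and $\varphi(p_i)\ge Ks^{p_i}$. In the last two cases, a split with two annuli and a merge with one, three old holes disappear and no new one remains. They contribute at most $CN^2/K^3$.
\end{proof}

Let $\Lambda_R$ be the number of triangles of a core that lie on loops longer than $R$. Define $F^{\delta,R}$ like $F$, with an extra factor $e^{\delta\Lambda_R}$ in the weight.

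\begin{prop}\label{prop:upper}
Let $\delta\ge0$ with $t'=te^\delta<t_c$. Let $r(t')<s<x_0<x<c(t')-r(t')$, with $y(x)>0$. For every $\eta>0$ there are $R$ and $C$ such that for all $N$, $\p$ and $m\ge1$,
\[
F^{\delta,R}(\p,m)\le e^{CN^{4/5}}\Big(\frac{(1+\eta)\,m}{e\,(V(x)-V(x_0))}\Big)^mH_x(\p).
\]
\end{prop}

\begin{proof}
By concavity, $\beta$ is bounded below on $[s,x]$ by a positive constant. Put $M=m/(V(x)-V(x_0))$, and define $x_0<x_1<\dots<x_m=x$ by $V(x_j)=V(x_0)+j/M$. We show, by induction on the maximal number of edges, that
\[
F^{\delta,R}(\p,j)\le\Gamma^jH_{x_j}(\p)\quad(0\le j\le m),\qquad\Gamma=(1+\eta)M/e+C_1N^{4/5},
\]
for a large constant $C_1$. This suffices, since $m/M$ is a constant. The bound holds for the empty core, which is the only core with $j=0$.

For any other core, make a step on the first hole, and write $H'_\xi=\prod_{i\ge2}\varphi(p_i)$. The modified weight of a removed piece is at most its weight at $t'$, and equals its weight at $t$ if it has at most $R$ triangles. So for $R$ large, the two sums in \eqref{eq:beta}, taken with modified weights, add up to at most $1-\beta(\xi)/(1+\eta)$ at every $\xi\in[s,x]$. Cells and folds thus contribute at most
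\begin{equation}\label{eq:slack}
\Gamma^jH_{x_j}(\p)-\frac{\Gamma^j}{1+\eta}\big(\beta(x_j)x_j^{p_1}+\beta(s)Ks^{p_1}\big)H'_{x_j}.
\end{equation}

For the jumps we use Lemma~\ref{lem:jump} with $\xi=x_{j-1}$. Its hypothesis holds by Lemma~\ref{lem:ann} at $t'$. Hole $i$ offers at most $p_i$ targets, so the main terms add up to at most $\xi^{-1}\partial_\xi(\xi^{p_1}H'_\xi)$. Now $\xi^{p_1}H'_\xi$ is a polynomial in $\xi$ with non-negative coefficients, and $k\xi^k\le x_j^k/(e\log(x_j/\xi))$ for all $k$. So jumps contribute at most
\[
\Gamma^{j-1}\Big(\frac{x_j^{p_1}H'_{x_j}}{e\,x_{j-1}^2\log(x_j/x_{j-1})}+CN^{4/5}H_{x_j}(\p)\Big).
\]
Since $V'(\xi)=\xi\beta(\xi)$, we have $1/(x_{j-1}^2\log(x_j/x_{j-1}))\le\beta(x_j)(M+C)$. For $C_1$ large, the jumps are therefore absorbed by the negative term in \eqref{eq:slack}.
\end{proof}

Take $\delta=0$, let $x_0\downarrow r$ and $\eta\downarrow0$, and note that $H_x$ increases with $s$. We find that for any $r<s<x<c-r$ with $y(x)>0$,
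\begin{equation}\label{eq:upper}
F(\p,m)\le e^{o(N)}\Big(\frac m{eV(x)}\Big)^mH_x(\p),\qquad\text{uniformly in $\p$ and }m\le4N.
\end{equation}

\subsection{Cutting along the non-contractible loops}

Consider a configuration with $2N$ triangles and genus $g\ge2$, and put $m=2g-2$. Removing the rings of its non-contractible loops leaves annuli and a core of Euler characteristic $-m$. The rings and these annuli form chains ring--annulus--$\cdots$--ring, which we call {\bf tubes}. No chain closes up, because $g\ne1$. A tube is {\bf thin} if it is a single ring, and {\bf thick} otherwise.

Order the $\nu$ tubes, order the two ends of each, and mark a side on each end, all uniformly at random. The resulting list $\Sigma$ is the {\bf skeleton}. Let $\p=(p_1,\dots,p_{2\nu})$ be the lengths of the ends, and let $P=\sum p_i$. There are $\nu!\,2^\nu\prod p_i$ ways to make the choices, and the skeleton and the core determine the configuration up to its root. So $\Sigma$ contributes to $t^{2N}Z_{N,g}$ at most
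\begin{equation}\label{eq:decomp}
\frac{6N\wt(\Sigma)F(\p,m)}{\nu!\,2^\nu\prod p_i}\le e^{o(N)}\pi(\Sigma)\Big(\frac x{x_*}\Big)^P\Big(\frac m{eV(x)}\Big)^m,
\quad\text{where}\quad
\pi(\Sigma):=\frac{\wt(\Sigma)\,x_*^P\,(2K)^{2\nu}}{\nu!\,2^\nu\prod p_i}.
\end{equation}
Here $x$ is as in \eqref{eq:upper}, and we used $H_x(\p)\le(2K)^{2\nu}x^P$.

If there is no non-contractible loop, we slit an uncrossed edge that lies outside all the discs bounded by loops. This gives a core counted by $F((2),m+1)$. So the right-hand side of \eqref{eq:decomp} also bounds the contribution of the empty skeleton.

We view $\pi$ as a measure on the skeletons with at most $2N$ triangles. Orient each thin tube with its first end on the left, and give each of its triangles the sign $+1$ or $-1$ according to whether its free side is on the left or on the right. Such a triangle is {\bf $(k,\eta)$-balanced} if its ring has length at least $k$, and the $k$ consecutive signs starting from it have a sum in $[-\eta k,\eta k]$.

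\begin{lemma}\label{lem:skel}
The total mass of $\pi$ is at most $e^{o(N)}$. For every $\eta>0$ and every large enough $k$, the following hold outside a set of exponentially small mass: $\nu\le\eta N$; the thick tubes contain at most $\eta N$ triangles; at most $\eta N$ triangles of thin tubes are not $(k,\eta)$-balanced.
\end{lemma}

\begin{proof}
The total mass is at most $\exp(4K^2S)$, where $S$ is the sum of $\wt\cdot x_*^{p_1+p_2}/(2p_1p_2)$ over single tubes with at most $2N$ triangles.

The thin tubes with ends $(i,j)$ contribute $n\binom{i+j}i(hx_*)^{i+j}/(2(i+j))$, and $hx_*=1/2$. In all they contribute $O(\log N)$.

A thick tube is an annulus with a ring in each hole. The rings that fit in a hole of perimeter $i$, weighted by $x_*$ per side of their other end, have total weight at most $n(c-x_*)^{-i}$. So the thick tubes contribute at most $n^2\sum_{i,j}\Ann(i,j)(c-x_*)^{-i-j}$. This is finite by Lemma~\ref{lem:ann}, since $r(c-r)<(c/2)^2$. It remains finite if $t$ is replaced by $te^\delta$ for a small $\delta>0$, keeping $x_*$ fixed.

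Hence $\pi$ has mass at most $\exp(CN^{4/5}\log N)$, even with an extra factor $e^\delta$ per tube and per triangle of a thick tube. Markov's inequality gives the first two properties.

Given the lengths of the thin tubes, and up to rotating each of them, their signs are i.i.d.\ uniform under $\pi$, except that constant sequences are left out. For $k$ large, the expected number of unbalanced triangles on rings of length at least $k$ is at most $\eta N/4$. One sign affects at most $k$ triangles, so McDiarmid's inequality applies. The shorter rings contain at most $k\nu$ triangles, which the first property controls.
\end{proof}

Summing \eqref{eq:decomp} and letting $x\uparrow x_t$, we obtain for every $t<t_c$
\begin{equation}\label{eq:Zupper}
t^{2N}Z_{N,g}\le e^{o(N)}\Big(\frac m{eA(t)}\Big)^m .
\end{equation}

\subsection{The lower bound}

We match \eqref{eq:Zupper} by building configurations along a random sequence of steps. Random walks are also used in \cite{EFLW} to solve linear recurrences in large genus.

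\begin{prop}\label{prop:lower}
If $g/N\to\Theta(t)$, then $t^{2N}Z_{N,g}\ge e^{-o(N)}(m/(eA(t)))^m$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$ and put $M=(1-\eta)m/A$. Choose $r<x_0<x<x_t$ so that the four functions $\xi$, $V(\xi)$, $D(\xi)$ and $\xi y(\xi)$ vary by at most $\eta^2$ on $[r,x_0]$ and on $[x,x_t]$. Let $P_0=2\lfloor Mxy(x)/2\rfloor$. We start from a ring, rooted at a crossed side, with $P_0/2$ free sides on each end. These rings have total weight $nh^{P_0}\binom{P_0}{P_0/2}=x_*^{-P_0}e^{o(N)}$. It remains to build a connected patch with two holes of perimeter $P_0/2$, Euler characteristic $-m$ and $2N-P_0$ triangles.

\emph{Instructions.} Let $T=\lfloor M(x^2-x_0^2)/2\rfloor$ and $\xi_i=(x^2-2i/M)^{1/2}$. For $0\le i<T$ draw independent instructions as follows: a given cell of degree $k$, with probability $\wt\cdot\xi_i^{k-2}$; a fold on a given side with a given disc of perimeter $j$, with probability $\wt\cdot\xi_i^{-j-2}$; a jump, with probability $\beta(\xi_i)$. These add up to $1$ by \eqref{eq:beta}.

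At $\xi=\xi_i$, the mean change of the total perimeter is $-\xi\beta'-2\beta=-(\xi y)'/\xi$, the probability of a jump is $V'/\xi$, and the mean number of triangles used is $D'/\xi$. All increments have uniformly exponential tails, and $\xi_i-\xi_{i+1}\sim1/(M\xi_i)$. Hence, with probability tending to $1$, no instruction changes the perimeter by more than $\log^2N$, and after $i$ instructions
\[
\text{perimeter }P_i=M\xi_iy(\xi_i),\quad\#\text{jumps}=M(V(x)-V(\xi_i)),\quad\#\text{triangles}=M(D(x)-D(\xi_i)),
\]
up to errors $o(N)$, uniformly in $i\le T$. Fix such a sequence of instructions.

\emph{Execution.} We execute each instruction at the marked side of a longest hole. At a jump we remove no annulus, and we allow every target except those that would split off a hole shorter than $N^{2/3}$. The sum of $\max(N^{2/3}-p,0)$ over the perimeters $p$ of the holes then grows by at most $\log^2N$ per step. So there are always $O(N^{1/3}\log^2N)$ holes. As $P_i\ge N/C$, the longest hole is much longer than this, and every instruction can be executed.

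A jump has $P_i-o(N)=(1+o(1))M\xi_i^2\beta(\xi_i)$ allowed targets. Let $j$ be the number of jumps. The total weight of the executions is the probability of the sequence multiplied by
\[
e^{o(N)}M^j\prod_{i<T}\xi_i^{P_i-P_{i+1}}=e^{o(N)}(M/e)^j\,x^{P_0}x_0^{-P_T}.
\]
The equality is a summation by parts, using $M\int_{x_0}^xy=j+o(N)$.

\emph{Closing.} Merge all holes into the longest one, by $O(N^{1/3}\log^2N)$ further jumps. We must still produce Euler characteristic $-m'$ with $v'$ triangles, where by Lemma~\ref{lem:theta}
\[
m'=(\eta+O(\eta^2))\,m,\qquad v'=(\eta+O(\eta^2))\,2N .
\]
Since $\Theta(t)<1/2$, we have $v'\ge2m'+2$. Attach $v'$ empty triangles one after the other, each raising the perimeter by one.

The perimeter is now even, because all steps preserve the parity of the perimeter plus the number of unused triangles. Also $m'$ is odd, because each jump changes the number of holes by one. We glue the sides of the hole in pairs so as to form a unicellular map of genus $g'=(m'+1)/2$. There are $(4g'-1)!!/(2g'+1)\ge m'!/2$ such gluings of a $4g'$-gon \cite{WL}, and at least as many for a larger even polygon.

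Read backwards, the construction shows that the patch still to be built is at all times connected and of positive genus. So no jump detaches a disc, and all the choices can be read off the final configuration. Summing over the sequences of instructions,
\[
t^{2N}Z_{N,g}\ge e^{o(N)}(x/x_*)^{P_0}\,x_0^{-P_T}\,t^{v'}(M/e)^{m-m'}(m'/e)^{m'} .
\]
Here $P_T=O(\eta^2N)$. Moreover either $x_t=x_*$, or $y(x_t)=0$ and $P_0=O(\eta^2N)$. The right-hand side is thus at least $(m/(eA))^m\exp(-CN\eta\log\frac1\eta)$, and we let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enum}]
By Lemma~\ref{lem:theta}, $\Theta$ is continuous with range $(0,1/2)$. By \eqref{eq:Zupper}, Proposition~\ref{prop:lower} and Stirling's formula, the asymptotic formula holds at any $t$ with $\Theta(t)=\theta$, and any such $t$ minimizes $-\log t-\theta\log A(t)$. Adding the two resulting inequalities for $t_1<t_2$ gives
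\[
\big(\Theta(t_1)-\Theta(t_2)\big)\big(\log A(t_1)-\log A(t_2)\big)\ge0 ,
\]
so $\Theta$ is non-increasing.

Let $t_*\in[0,t_c]$ be such that $y_0>0$ exactly for $t<t_*$. Then $\Theta$ is analytic on $(0,t_*)$, where $x_t=x_*$, and on $(t_*,t_c)$, where $x_t$ is a simple zero of $y$. It is constant on neither interval, since it does not attain its limits $1/2$ and $0$. So it is strictly decreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
Put $\theta_c=\Theta(t_*)$, with $\Theta(0)=1/2$ and $\Theta(t_c)=0$. We have $t_*=0$ if and only if $a\le0$, that is $\kappa\le1/2$. Proposition~\ref{prop:sign} says when $t_*=t_c$.

Let $0<t_*<t_c$. For $t$ near $t_*$, the function $y$ has a simple zero $x^\circ(t)$ near $x_*$, and $A^\circ(t)=V(x^\circ(t))$ is analytic. For $t\ge t_*$ we have $A=A^\circ$. For $t\le t_*$, $A$ is the analytic function
\[
V(x_*)=A^\circ(t)-C(t-t_*)^2+O(|t-t_*|^3),
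\]
where $C>0$ because $\dot y_0\ne0$. So $A''(t_*^-)<A''(t_*^+)$, whence $\Theta'(t_*^-)<\Theta'(t_*^+)\le0$. As $y(x_*)$ vanishes linearly at $t_*$, so does $\rho$ at $\theta_c$.

Finally, $f$ is a minimum of affine functions with a continuous minimizer, so $f'(\theta)=-\log A(t_\theta)$. This function is continuous, and its one-sided derivatives at $\theta_c$ differ.
\end{proof}

\section{The long loops}\label{sec:loops}

From now on $g/N\to\theta$, $t=t_\theta$, $\rho=\rho(\theta)$ and $\P=\P_{N,g}$. We write w.h.p.\ for ``with probability tending to one''. By \eqref{eq:decomp} and Proposition~\ref{prop:lower}, whenever $y(x)>0$,
\begin{equation}\label{eq:PSigma}
\P(\text{the skeleton is }\Sigma)\le e^{o(N)}\pi(\Sigma)\,(x/x_*)^P\,(A/V(x))^m .
\end{equation}
Letting $x\uparrow x_t$ shows that the properties in Lemma~\ref{lem:skel} hold w.h.p.

\begin{proof}[Proof of Theorem~\ref{thm:loops}(i)]
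For $x=x_te^{-\delta}$ we have $(A/V(x))^m=\exp(2\rho\delta N+O(\delta^2N)+o(N))$. With a small $\delta>0$, \eqref{eq:PSigma} shows that $P\le2(\rho+\eta)N$ w.h.p., for every $\eta>0$. If $\rho>0$, then $x_t=x_*$ and $y(x_*)>0$, so we may also take $\delta<0$, which gives the matching lower bound. The total length of the non-contractible loops differs from $P$ by at most the number of triangles in thick tubes. This proves the first claim.

Next, use Proposition~\ref{prop:upper} in place of \eqref{eq:upper} in \eqref{eq:decomp}, with $\delta>0$ small, $\eta=\delta^2$, $x=x_t-\delta^2$ and $x_0=r(te^\delta)+\delta$. By Lemma~\ref{lem:disc}(ii), $V(x_0)=O(\delta^{3/2})$. So for some $R=R(\delta)$,
\[
\E\big[e^{\delta\Lambda_R}\big]\le\exp\big(C\delta^{3/2}N+o(N)\big),
\]
with $C$ independent of $\delta$. Hence $\Lambda_R\le2C\sqrt\delta N$ w.h.p. A contractible loop lies in the core or in a thick tube, and the root is uniform. The second claim follows.
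\end{proof}

\subsection{Contacts}

In the rest of this section $\rho>0$. We write $x=x_*$, $\beta=\beta(x_*)>0$, $M=m/A$ and $\bar P=2\rho N$, so that $\bar P\sim Mx^2\beta$.

Consider the $P$ sides on the ends of the skeleton. Let $\mathcal L_R$ be the set of ordered pairs of such sides that are glued to each other, and that do not lie within distance $R$ on a common end. The next lemma says that these pairs are uniformly spread.

\begin{lemma}\label{lem:contact}
Let $\eta>0$ and let $R$ be large enough. Let $\psi(\xi,\zeta)\in[0,1]$ be any function of two sides, which may depend on $N$ and $\Sigma$. Then w.h.p.
\[
\Big|\frac1P\sum_{(\xi,\zeta)\in\mathcal L_R}\psi(\xi,\zeta)-\frac\beta{P^2}\sum_{\xi,\zeta}\psi(\xi,\zeta)\Big|\le2\eta .
\]
\end{lemma}

\begin{proof}
For a side $\xi$, let $(X^1,X^2,X^3)(\xi)$ be $(\psi(\xi,\zeta),1-\psi(\xi,\zeta),0)$ if $(\xi,\zeta)\in\mathcal L_R$ for some $\zeta$, and $(0,0,1)$ otherwise. Put $\alpha_1=\beta P^{-2}\sum\psi$, $\alpha_2=\beta-\alpha_1$ and $\alpha_3=1-\beta$. Both triples add up to $1$. So it suffices to show, for each $i$, that w.h.p.\ the average of $X=X^i$ over all sides is at most $\alpha+\eta$, where $\alpha=\alpha_i$. (A total mass argument of this kind is also used in \cite{ACCR}.)

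Let $\eta'$ be much smaller than $\eta^2$. We may assume that $|P-\bar P|\le\eta'N$. Choose $s<x$ close to $x$, and then $R$ large, so that
\begin{equation}\label{eq:choice}
\sum_kq_k\max(s^{k-2},x^{k-2})+2\sum_jW_js^{-j-2}\le1-\beta+\eta',\qquad2\sum_{j\ge R-1}W_js^{-j-2}\le\eta' .
\end{equation}

\emph{A short exploration.} Sample $T=\lfloor\tau N\rfloor$ independent uniform sides $\xi_1,\dots,\xi_T$, where $\tau>0$ is small and chosen last. Call a side \emph{clean} if no side within distance $R$ of it on its end has yet been used by a step. For $i=1,\dots,T$, make a step of the core at $\xi_i$ if it is clean. The \emph{cost} of a step is $2$ plus the degree of the removed cell, or $2$ plus the total perimeter of the removed disc or annuli. We stop early if the total cost exceeds $\eta'N/R$.

To an outcome that changes the perimeters from $\p$ to $\p'$ we assign the \emph{mass}
\[
\wt(\text{removed pieces})\,\frac{H_x(\p')}{H_x(\p)}\,M^{-\mathbf 1_{\text{jump}}} .
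\]
After $j\le T$ jumps, we bound the weight of the remaining core by \eqref{eq:upper}, and use
\[
\Big(\frac{m-j}{eA}\Big)^{m-j}\le\Big(\frac m{eA}\Big)^mM^{-j}e^{j^2/m}.
\]
It follows that the probability of seeing a given skeleton $\Sigma$, a given sample and given outcomes is at most
\begin{equation}\label{eq:transcript}
e^{C\tau^2N+o(N)}\,\pi(\Sigma)\,P^{-T}\times(\text{product of the masses}).
\end{equation}

\emph{One step.} We have $\varphi(p+d)\le\max(s^d,x^d)\varphi(p)$. So by \eqref{eq:choice}, cells and folds have total mass at most $1-\beta+\eta'$. At a clean side, all of them except a mass $\eta'$ give $X^3=1$. By Lemma~\ref{lem:jump}, each target has mass at most $1/(Mx^2)=(1+O(\eta'))\beta/P$, up to errors that add up to $O(N^{-1/5})$.

Before stopping, at most $\eta'N$ targets are not sides of the skeleton, and at most $3\eta'N$ sides are not clean. Let $\tilde X_i=X(\xi_i)$ if $\xi_i$ is clean, in which case the outcome determines it. Otherwise let $\tilde X_i=1$, with mass $1$. Averaged over $\xi_i$, the total mass is at most $1+O(\eta')$, and the integral of $\tilde X_i$ is at most $\alpha+O(\eta')$. So for $\lambda\in[0,1]$ the integral of $e^{\lambda\tilde X_i}$ is at most $\exp(\lambda\alpha+\lambda^2+O(\eta'))$.

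\emph{Conclusion.} Take $\lambda=\eta/4$ and sum \eqref{eq:transcript}. The probability that we do not stop early and that $\sum_i\tilde X_i\ge(\alpha+\eta/2)T$ is at most
\[
\exp\big(-(\eta^2/16-O(\eta'))T+C\tau^2N+o(N)\big).
\]
For a small $\delta>0$, the integral of $e^{\delta\cdot\text{cost}}$ is bounded at each step, by Lemmas~\ref{lem:ann} and~\ref{lem:jump}. So the probability of stopping early is at most $C^T\exp(-\delta\eta'N/R+C\tau^2N+o(N))$. Both bounds tend to $0$ if $\tau$ is small.

On the other hand, if the average of $X$ exceeds $\alpha+\eta$, then by the law of large numbers $\sum_i\tilde X_i\ge\sum_iX(\xi_i)\ge(\alpha+\eta/2)T$ with conditional probability tending to $1$. The lemma follows.
\end{proof}

\subsection{Flips}

A {\bf chord} is an ordered pair $(u,v)$ of visited triangles glued along their free sides. It is \emph{merging} if $u$ and $v$ are on different loops, whose lengths we denote by $\ell(u)$ and $\ell(v)$. It is \emph{splitting} if they are on the same loop and their free sides are on the same side of it. In that case we orient the loop with these sides on its left, and let $d(u,v)$ be the number of steps from $u$ to $v$. In both cases $\boldsymbol\ell$ denotes the multiset of the lengths of the loops that contain neither $u$ nor $v$.

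\begin{lemma}\label{lem:flip}
For every function $\Psi\ge0$,
\[
\E\sum_{(u,v)\text{ merging}}\Psi\big(\ell(u),\ell(v),\boldsymbol\ell\big)=n\;\E\sum_{(u,v)\text{ splitting}}\Psi\big(d(u,v),d(v,u),\boldsymbol\ell\big).
\]
\end{lemma}

\begin{proof}
The two triangles of a chord form a quadrilateral whose four sides are crossed. Replace its diagonal by the other one. The two new triangles are visited, and form a chord. This operation is an involution, and it preserves the genus, the number of triangles, the number of visited triangles and the other loops.

If the two strands through the quadrilateral belong to different loops, the flip joins them. If they belong to one loop, the flip cuts it in two exactly when the strands run in opposite directions. On an oriented surface this means that the chord is splitting, and the new loops then have lengths $d(u,v)$ and $d(v,u)$.

We thus have a bijection between unrooted configurations with a marked splitting chord and those with a marked merging chord, and it multiplies the weight by $n$. Each of these has exactly $6N$ rootings.
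\end{proof}

\subsection{The limit law}

Lemmas~\ref{lem:contact} and~\ref{lem:flip} say that the loop lengths are asymptotically reversible for a split-and-merge dynamics, whose link with Poisson--Dirichlet laws is well known \cite{DMZZ,GUW}. We conclude by computing moments.

\begin{proof}[Proof of Theorem~\ref{thm:loops}(ii)]
For integers $k_1,\dots,k_j\ge1$ let
\[
S(k_1,\dots,k_j)=\sum\prod_{i=1}^j\big(|\mathcal C_i|/\bar P\big)^{k_i},
\]
where the sum is over the $j$-tuples $(\mathcal C_1,\dots,\mathcal C_j)$ of distinct thin tubes, and $|\mathcal C|$ is the length of $\mathcal C$. These variables are bounded. We pass to a subsequence along which all their expectations converge, with limits $\bar S(k_1,\dots,k_j)$.

Fix $j\ge2$ and $\eta\in(0,1/2)$. Take $R$ as in Lemma~\ref{lem:contact}, and then $R'\ge4(R+1)$ large. W.h.p., at most $\eta N$ triangles lie on loops longer than $R'$ outside the thin tubes, and at most $\eta N$ triangles of thin tubes are not $(R',\eta)$-balanced. We apply Lemma~\ref{lem:flip} with
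\[
\Psi(l,l',\boldsymbol\ell)=\frac{\mathbf 1_{l,l'>R'}}{\bar P}\Big(\frac l{\bar P}\Big)^{k_1-1}\Big(\frac{l'}{\bar P}\Big)^{k_2-1}\sum\prod_{i=3}^j\Big(\frac{l_i}{\bar P}\Big)^{k_i},
\]
where $l_3,\dots,l_j$ are the lengths of distinct loops of $\boldsymbol\ell$ that are longer than $R'$. Note that $\Psi\le C/N$. Up to an error $O(\eta)$ on each side, we may keep only the chords with both triangles in thin tubes, and let the last sum run over the other thin tubes. Then $\Psi$ depends only on $\Sigma$ and on the two free sides.

All the merging chords that we keep belong to $\mathcal L_R$. By Lemma~\ref{lem:contact}, the left-hand side is $\beta\,\E S(k_1,k_2,k_3,\dots,k_j)+O(\eta)$ for large $N$.

Suppose that a splitting chord with $d(u,v),d(v,u)>R'$ is not in $\mathcal L_R$. Then one of the two arcs between $u$ and $v$ contains at most $R+1$ triangles of their sign, so $u$ or $v$ is unbalanced. These chords contribute $O(\eta)$. Writing $\sigma_u$ for the sign of $u$, Lemma~\ref{lem:contact} turns the sum over splitting chords into
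\[
\frac\beta P\sum_{u\ne v\text{ in the same thin tube}}\frac{1+\sigma_u\sigma_v}2\,\Psi\big(d(u,v),d(v,u),\boldsymbol\ell\big)+O(\eta),
\]
where the loop is oriented with the free side of $u$ on its left.

By balance, the signs on any arc add up to $O(\eta N)$. For fixed $u$, the factor $\Psi$ has total variation $O(1/N)$ as $v$ goes around the loop. Summing by parts, the terms $\sigma_u\sigma_v$ contribute $O(\eta)$. What is left is a Riemann sum for a Beta integral. Letting $N\to\infty$ and $\eta\to0$, and dividing by $\beta$, we obtain
\[
\bar S(k_1,k_2,k_3,\dots,k_j)=\frac n2\,\frac{(k_1-1)!\,(k_2-1)!}{(k_1+k_2-1)!}\;\bar S(k_1+k_2,k_3,\dots,k_j).
\]

By iteration, for fixed $k=\sum k_i$ the number $\bar S(k_1,\dots,k_j)$ is proportional to $(n/2)^j\prod(k_i-1)!$. Summing $S$ over the set partitions of $\{1,\dots,k\}$, with the $k_i$ as block sizes, gives $S(1)^k$, which tends to $1$ in probability. This fixes the constant:
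\[
\bar S(k_1,\dots,k_j)=\frac{(n/2)^j\prod_i(k_i-1)!}{\frac n2(\frac n2+1)\cdots(\frac n2+k-1)} .
\]
So the partition induced by the thin tubes on $k$ uniform triangles of their union converges in law to the Ewens distribution of parameter $n/2$, whatever the subsequence. By Kingman's continuity theorem \cite[Chapter~2]{Pitman}, convergence of these partitions for every $k$ implies that the ranked frequencies converge to $\mathrm{PD}(n/2)$. All the other loops have length $o(N)$ in probability, by part (i) and Lemma~\ref{lem:skel}.
\end{proof}

\section{Remarks and questions}

\paragraph{The Ising model.}
For $n=1$ and $\kappa<1$, the loops are the high temperature expansion of the Ising model with one spin per triangle and inverse temperature $\operatorname{arctanh}\kappa$. The identity $(1-\kappa_*(1))/(1+\kappa_*(1))=(2\sqrt7-1)/27$ matches the planar critical point of Boulatov and Kazakov \cite{BK}. By Theorem~\ref{thm:phase}, at every temperature strictly between the planar critical temperature and that of the cubic tree, there is a transition as the genus increases.

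\paragraph{Large loop weights.}
The value $n=2$ plays no role in Theorems~\ref{thm:enum} and~\ref{thm:loops}. It appears only in the phase diagram: for $n>2$ and any $\kappa>1/2$, macroscopic loops exist, but only above a positive density of handles.

\paragraph{Open questions.}
We end with three problems that our results leave open.

\begin{open}
Find the subexponential factor in Theorem~\ref{thm:enum}, and the order of $\ell_1$ at $\theta=\theta_c$.
\end{open}

\begin{open}
Is $\theta_c(n,\kappa)$ non-increasing in $\kappa$? Theorem~\ref{thm:phase} gives a unique transition in $\theta$ at fixed $\kappa$, but says less about varying $\kappa$ at fixed $\theta$.
\end{open}

\begin{open}
Describe the local limit of $\P_{N,g}$ in the two phases. When $\rho>0$, the terms of \eqref{eq:beta} at $x=x_*$ should be the peeling probabilities seen from an infinite loop.
\end{open}

\end{document}
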